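# Invertible elements in subspaces of finite codimension, and a winding-number test for meromorphic extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-codimensional subspace of a commutative unital complex Banach algebra either contains an exponential or lies in a maximal ideal. This extends the Gleason–Kahane–Żelazko theorem to every finite codimension. We also obtain the noncommutative version. Combining the theorem with a construction of Globevnik, we answer his question on meromorphic extension for all continuous functions on finitely connected Jordan domains.

## 1. Introduction

All Banach algebras are complex and unital, with ‖1‖ = 1. Write exp A = {eˣ : x ∈ A}, and let G(A) be the identity component of the invertible group, that is, the set of finite products of exponentials.

### The Gleason–Kahane–Żelazko problem in finite codimension

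Gleason [Gl] and Kahane–Żelazko [KZ] proved that a hyperplane in a commutative Banach algebra that contains no invertible element is a maximal ideal. Żelazko [Z] removed commutativity.

The problem for higher codimension goes back to Warner and Whitley [WW]; see Jarosz's survey [J2]. A commutative algebra has *property P(k,n)* if, whenever each element of a closed subspace of codimension n has at least k zeros in the character space, the subspace has at least k common zeros. For k ≥ 2 this can fail: consider the functions vanishing at the origin in the ball algebra of ℂ². The general problem is whether **every commutative Banach algebra has P(1,n) for every n**.

Earlier positive results concern special algebras:

- Jarosz [J1] proved P(k,n) for C(S), with S compact metric.
- Chen [Ch] and Garimella–Rao [GR] treated further function algebras, including algebras of differentiable functions.
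- Rao [Ra] treated regular self-adjoint algebras.

To my knowledge the general problem has remained open for every n ≥ 2. We solve it.

**Theorem A.** *Let M be a subspace of finite codimension in a commutative Banach algebra A. If M lies in no maximal ideal, then M contains an element of exp A.*

Section 3 deduces that exp A is weakly dense in every Banach algebra. It also shows that every singly generated algebra, such as the disc algebra, has P(k,n) for all k and n.

For noncommutative algebras, Aupetit [A1] and Christensen [Cr] studied linear maps into matrices that send invertible elements to invertible matrices. We only need to assume that invertible elements avoid the kernel.

**Theorem B.** *Let M be a subspace of finite codimension n in any Banach algebra A. The following are equivalent.*

1. *M contains no invertible element.*
2. *M ∩ G(A) = ∅.*
3. *There is a continuous homomorphism π of A onto a matrix algebra M_d(ℂ) such that every matrix in π(M) is singular.*

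*In condition 3, necessarily d ≤ n.*

### Globevnik's question

Let D ⊂ ℂ be a bounded domain whose boundary bD consists of finitely many disjoint simple closed curves. Let A(D) be the algebra of functions continuous on the closure of D and holomorphic in D. Let W denote the winding number along bD.

Globevnik proved that f ∈ C(bD) extends meromorphically with at most N poles if and only if W(Pf+Q) ≥ −N for all P, Q ∈ A(D) with Pf+Q zero-free on bD [G3, G4]. For N = 0 one can take P ≡ 1 [G1]. He asked whether this remains true for N ≥ 1 [G4, final Question]. The best previous answer I know is due to Raghupathi and Yattselev [RY]: yes, if D is the disc (or a bi-Lipschitz conformal image of it) and f is Hölder continuous of exponent greater than 1/2. We remove both restrictions.

**Theorem C.** *A function f ∈ C(bD) extends meromorphically through D with at most N poles, counted with multiplicity, if and only if W(f+h) ≥ −N for every h ∈ A(D) such that f+h has no zero on bD.*

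The two problems are linked by the key idea of [G1, G2]. There one multiplies f by z−a, extends harmonically, and subtracts a holomorphic function so that the real part has no zero on the boundary. This produces winding number −1. With (z−a)ᵐ in place of z−a, finitely many linear obstructions appear. Theorem A lets us remove them by multiplying f by an exponential, which changes no winding number.

## 2. Proof of Theorem A

In this section all algebras are commutative. Then exp A is an open multiplicative group, and

$$u\in\exp A,\quad \|u^{-1}a\|<1\quad\Longrightarrow\quad u-a\in\exp A. \tag{1}$$

Give ℂⁿ the Euclidean norm. For a bounded linear map Λ: A → ℂⁿ and a ∈ A, put (aΛ)(b) = Λ(ab). The weak\* topology on such maps is pointwise convergence. We say that Λ *omits zero* if 0 ∉ Λ(exp A). In that case uΛ also omits zero for every u ∈ exp A.

**Lemma 1.** *Let Λ: A → ℂⁿ be bounded and surjective, and let S ⊂ Λ(exp A) be compact. There are a weak\* neighbourhood 𝒰 of Λ and a compact set K ⊂ exp A such that Λ′(K) ⊃ S for all Λ′ ∈ 𝒰. In particular, a bounded surjective weak\* limit of maps that omit zero also omits zero.*

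*Proof.* Let R: ℂⁿ → A be a linear right inverse of Λ. For v ∈ S choose u_v ∈ exp A with Λ(u_v) = v, and choose ρ_v > 0 so that

$$K_v=\{u_v+Rw:\ |w|\le4\rho_v\}\subset\exp A.$$

Cover S by finitely many balls B(v,ρ_v), and let K be the union of the corresponding sets K_v. Define 𝒰 by the conditions ‖Λ′R−I‖ < 1/2 and |Λ′(u_v)−v| < ρ_v for these finitely many v.

If Λ′ ∈ 𝒰 and v′ ∈ B(v,ρ_v), then w = (Λ′R)⁻¹(v′−Λ′(u_v)) satisfies |w| ≤ 4ρ_v and Λ′(u_v+Rw) = v′. For the last assertion, take S = {0}. ∎

Call (A,L) a *counterexample* if L: A → ℂⁿ is bounded and surjective, L omits zero, and no linear combination of its coordinates is a character. If Theorem A fails for M, then the closure of M also misses the open set exp A. The quotient map by this closure is then a counterexample.

Suppose counterexamples exist, and take one with n minimal among all algebras. Clearly n ≥ 1.

### Step 1. A local bound

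Given v ≠ 0, compose L with a linear surjection ℂⁿ → ℂⁿ⁻¹ with kernel ℂv. By minimality the composition does not omit zero. So L(u) is a nonzero multiple of v for some u ∈ exp A. Rescaling u gives

$$L(\exp A)=\mathbb C^n\setminus\{0\}. \tag{2}$$

Apply Lemma 1 to L with S the unit sphere, and put C = max_{u∈K} ‖u⁻¹‖. Then

$$\Lambda\in\mathcal U\text{ and }\Lambda\text{ omits zero}\quad\Longrightarrow\quad\|\Lambda\|\le C. \tag{3}$$

Indeed, if |Λ(a)| = 1, choose u ∈ K with Λ(u) = Λ(a). Then u−a ∉ exp A, so (1) gives 1 ≤ ‖u⁻¹a‖ ≤ C‖a‖.

### Step 2. A minimal norm

We show that, keeping n fixed, we may assume

$$\sup_{k\ge0}r^{-k}\|p^kL\|=\infty\qquad\text{whenever }p\in A\text{ and }0<r<\|p\|. \tag{4}$$

Let 𝒮 be the set of submultiplicative seminorms q ≤ ‖·‖ on A for which L is q-bounded. Each such q has q(1) = 1. Let A_q be the completion of A/ker q, let ι: A → A_q be the natural map, and define L_q on A_q by L_q∘ι = L.

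Each (A_q,L_q) is a counterexample. Only the omission of zero needs proof. Given b ∈ A_q, choose x_j ∈ A with ι(x_j) → b. Then e^{x_j}L → (eᵇL_q)∘ι. The limit is surjective because eᵇι(A) is dense in A_q. By Lemma 1 it omits zero, and evaluating at 1 gives L_q(eᵇ) ≠ 0.

Now let |L(a)| = 1, and choose u ∈ K with L(u) = L(a). Applying (1) in A_q gives 1 ≤ q(u⁻¹a) ≤ Cq(a). Thus |L(a)| ≤ Cq(a) for all a ∈ A, with C independent of q ∈ 𝒮. Consequently the pointwise infimum of a chain in 𝒮 belongs to 𝒮. By Zorn's lemma, 𝒮 has a minimal element q.

Replace (A,L) by (A_q,L_q). By minimality and density, the norm is now the only submultiplicative seminorm dominated by the norm for which L is bounded.

Suppose that ‖pᵏL‖ ≤ Brᵏ for all k ≥ 0, and define

$$q'(a)=\inf\Big\{\sum_j\|a_j\|r^j:\ a=\sum_{j\ge0}a_jp^j\ \text{(a finite sum)}\Big\}.$$

This is a submultiplicative seminorm with q′ ≤ ‖·‖ and |L(a)| ≤ Bq′(a). Hence ‖p‖ = q′(p) ≤ r, which proves (4).

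Step 1 applies to the new pair, and from now on 𝒰 and C refer to it.

Since ‖pᵏL‖ ≤ ‖pᵏ‖‖L‖, (4) shows that the norm equals the spectral radius. So A is a uniform algebra on its character space X. Every uniform algebra has a strong boundary point (Bishop–de Leeuw; see [Br, Chapter 2]). That is, there is χ ∈ X with the following property.

**(P)** For every neighbourhood V of χ and every θ > 0, some p ∈ A satisfies χ(p) = ‖p‖ = 1 and |p| ≤ θ on X∖V.

Fix such a χ. Let 𝒪 be the weak\* closure of {uL : u ∈ exp A} in the space of bounded linear maps. It is invariant under multiplication by exp A. For v ∈ ℂⁿ, write vχ for the map a ↦ χ(a)v.

### Step 3. Creating a point mass

**Claim.** *L+vχ ∈ 𝒪 for some v ≠ 0.*

Since A = ℂ1 ⊕ ker χ, there are δ > 0 and a finite set Y₀ ⊂ ker χ such that Λ ∈ 𝒰 whenever |(Λ−L)(y)| ≤ δ for all y ∈ {1} ∪ Y₀.

Fix 0 < ε < 1/2 and a nonempty finite set {y₁,…,y_s} ⊂ ker χ containing Y₀. Define holomorphic maps on A by

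$$f(x)=L(e^x)-L(1)\in\mathbb C^n,\qquad g(x)=\big(L(e^xy_i)-L(y_i)\big)_{i=1}^s\in\mathbb C^{ns}.$$

It suffices to find x ∈ A with

$$|f(x)|=\delta,\qquad |g(x)|\le2\varepsilon\delta. \tag{5}$$

Indeed, let the finite set increase and let ε → 0. Along a subnet f(x) → v with |v| = δ, and then eˣL → L+vχ.

Suppose that (5) has no solution. By (P) there is p with

$$\|p\|=1,\qquad \|py_i\|\le\frac{\varepsilon}{10\sqrt s}\quad(1\le i\le s).$$

By (4) with r = 1/e, there are k and b with ‖b‖ ≤ 1 such that a = pᵏb satisfies |L(a)| > Ce⁻ᵏ. Here k ≥ 1, since ‖L‖ ≤ C. Moreover,

$$\|a\|\le1,\qquad \|a\,y_{i_1}\cdots y_{i_k}\|\le\Big(\frac{\varepsilon}{10\sqrt s}\Big)^k. \tag{6}$$

Let Z be the finite-dimensional span of the products a y_{i₁}⋯y_{i_j} with 0 ≤ j < k. Give Z any Hermitian norm |·|_Z, and put

$$\Omega=\{x\in Z:\ |f(x)|\le\delta,\ |g(x)|\le2\varepsilon\delta\}.$$

This set is closed and contains 0. By (3), ‖eˣL‖ ≤ C on Ω. Since (5) has no solution, |g| = 2εδ on the boundary of Ω in Z.

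For η > 0 consider the upper semicontinuous function

$$\Phi_\eta(x)=\frac{\varepsilon^2|f(x)|^2-|g(x)|^2}{\varepsilon^2\delta^2}+\frac1k\log\frac{|L(e^xa)|}{C}-\eta|x|_Z^2 .$$

(The last term is the usual penalty from the Omori–Yau maximum principle.) The first term is at most 1 on Ω and at most −3 on its boundary. The second term is at most 0 on Ω. Also Φ_η(0) ≥ −1.

Therefore Φ_η attains its maximum over Ω at an interior point x_η, and the second term is at least −2 there. So Λ_η = e^{x_η}L satisfies

$$\|\Lambda_\eta\|\le C,\qquad |\Lambda_\eta(a)|\ge Ce^{-2k}. \tag{7}$$

Let z ∈ Z. The Laplacian of t ↦ Φ_η(x_η+tz), t ∈ ℂ, is nonpositive at t = 0. The logarithmic term is smooth and subharmonic near t = 0. The derivatives of f and g at x_η in the direction z are Λ_η(z) and (Λ_η(zy_i))_i. Hence

$$\varepsilon^2|\Lambda_\eta(z)|^2-\sum_i|\Lambda_\eta(zy_i)|^2\le\eta\,\varepsilon^2\delta^2|z|_Z^2 .$$

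Let Λ be a weak\* cluster point of Λ_η as η → 0. It satisfies (7), and

$$|\Lambda(z)|^2\le\varepsilon^{-2}\sum_i|\Lambda(zy_i)|^2\qquad(z\in Z).$$

Apply this inequality k times, starting from z = a, and use (6):

$$|\Lambda(a)|^2\le\varepsilon^{-2k}\sum_{i_1,\dots,i_k}|\Lambda(a\,y_{i_1}\cdots y_{i_k})|^2\le C^2\,10^{-2k}.$$

Since e² < 10, this contradicts (7). The claim follows.

### Step 4. The contradiction

By the Hahn–Banach and Riesz theorems, L is represented by a regular ℂⁿ-valued measure μ on X. If μ({χ}) ≠ 0, put Λ = L and w = μ({χ}). Otherwise put Λ = L+vχ and w = v.

In both cases Λ ∈ 𝒪, the map Λ is represented by a regular measure with atom w ≠ 0 at χ, and Λ−L is a scalar multiple of wχ.

Take a net (p_α) from (P), with V shrinking to χ and θ → 0. For c ∈ ℂ, the functions e^{cp_α} are uniformly bounded and equal eᶜ at χ. They tend to 1 uniformly off each neighbourhood of χ. By regularity of the measure,

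$$e^{cp_\alpha}\Lambda\longrightarrow\Lambda+(e^c-1)w\chi\qquad\text{weak}^*.$$

Thus L+twχ ∈ 𝒪 for all t ∈ ℂ with at most one exception. Since 𝒪 is closed, this holds for all t.

Each map L+twχ is surjective. Otherwise a nonzero linear form γ on ℂⁿ would satisfy γ∘L = −tγ(w)χ. Since γ∘L ≠ 0, the character χ would be a linear combination of the coordinates of L.

By Lemma 1, every L+twχ therefore omits zero. But (2) gives u ∈ exp A with L(u) = w, and for t = −1/χ(u) we get (L+twχ)(u) = 0. This contradiction proves Theorem A. ∎

## 3. Consequences

**Corollary 2.** *Let A be commutative, let E ⊂ A\* be a finite-dimensional subspace, and let a ∈ A. There is u ∈ exp A with ℓ(u) = ℓ(a) for all ℓ ∈ E if and only if χ(a) ≠ 0 for every character χ ∈ E.*

*Proof.* Necessity is clear. Conversely, let M₀ be the common kernel of E. Then M₀+ℂa lies in no maximal ideal, so it contains an exponential m+ta with m ∈ M₀. Since exp A is open, we may take t ≠ 0. Divide by t. ∎

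**Corollary 3.** *In every Banach algebra A, the set exp A is weakly dense.*

*Proof.* To approximate a, pass to the commutative closed subalgebra generated by 1 and a. Distinct characters are linearly independent, so a finite-dimensional space of functionals contains only finitely many of them. Corollary 2 therefore applies to a+t1 for all small t ≠ 0. ∎

**Corollary 4.** *Suppose the polynomials in one element z are dense in A. Then every closed subspace M of finite codimension contains an element whose zeros in the character space are exactly the common zeros of M. In particular, A has P(k,n) for all k and n.*

*Proof.* We use the standard fact that a dense subspace meets a closed subspace of finite codimension in a dense subset of the latter.

Let I be the closed ideal generated by M. Then I ∩ ℂ[z] is dense in I, and it is a principal ideal of ℂ[z]. So I is the closure of gA for some g. The subspace M′ = {x : gx ∈ M} has finite codimension.

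Suppose M′ ⊂ ker χ for a character χ. Then χ(x) = ℓ(gx) for some bounded functional ℓ vanishing on M. Let J be the closure of g·ker χ. This ideal contains M ∩ gA, which is dense in M, so J = I. But ℓ(J) = 0 and ℓ(g) = 1, a contradiction.

By Theorem A, gu ∈ M for some u ∈ exp A. The zeros of gu are the common zeros of I, hence of M. ∎

## 4. Proof of Theorem B

We use two classical theorems of Kaplansky (see [A2, Chapters IV and V]).

**(K1)** If T is a bounded operator on a Banach space and each vector is annihilated by some nonzero polynomial in T, then a single nonzero polynomial annihilates T.

**(K2)** A semisimple Banach algebra in which every element has finite spectrum is finite-dimensional.

The next proof uses the maximal-rank argument familiar from the theory of locally linearly dependent operators.

**Lemma 5.** *Let M ⊂ A be a closed subspace of finite codimension with M ∩ G(A) = ∅, and let E ⊂ A\* be its annihilator. For each x ∈ A there are ℓ ∈ E∖{0} and a nonzero polynomial q such that ℓ(g q(x) h) = 0 for all g, h ∈ A.*

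*Proof.* Let S be the backward shift on complex sequences. Let 𝒬 be the space of all sequences modulo those annihilated by some nonzero polynomial in S. Every nonzero polynomial in S is injective on 𝒬. Hence 𝒬 has no nonzero finite-dimensional S-invariant subspace.

Define Θ(g,h): E → 𝒬 by sending ℓ to the class of (ℓ(gxᵏh))_{k≥0}. This is bilinear in (g,h), and

$$S\,\Theta(g,h)=\Theta(gx,h)=\Theta(g,xh).$$

If g, h ∈ G(A), then Θ(g,h) is not injective. To see this, let A_x be the closed unital subalgebra generated by x, and apply Theorem A to {a ∈ A_x : gah ∈ M}. It shows that a ↦ ℓ(gah) is a character of A_x for some ℓ ∈ E. The sequence ℓ(gxᵏh) is then geometric.

Call (g,h) ∈ G(A)² *maximal* if Θ(g,h) has the largest rank ρ among such pairs. If (g,h) is maximal and y ∈ A, then (g+ty,h) is maximal for small t. We claim that

$$(g,h)\text{ maximal and }\Theta(g,h)\ell=0\quad\Longrightarrow\quad\Theta(y,h)\ell=\Theta(g,y)\ell=0\ \text{ for all }y\in A. \tag{8}$$

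Choose ℓ₁,…,ℓ_ρ with linearly independent images under Θ(g,h). Suppose Θ(y,h)ℓ is outside the range of Θ(g,h). Then, for small t ≠ 0, the vectors Θ(g+ty,h)ℓ_i together with Θ(g+ty,h)ℓ = tΘ(y,h)ℓ are independent. This contradicts maximality. So the S-invariant subspace {Θ(y,h)ℓ : y ∈ A} is finite-dimensional, hence zero. The other half of (8) is symmetric.

Fix a maximal pair (g₀,h₀) and a nonzero ℓ ∈ ker Θ(g₀,h₀). By (8), ℓ ∈ ker Θ(g₀+ty,h₀). Applying (8) again gives Θ(g₀+ty,h)ℓ = 0 for all h and all small t. Thus Θ(y,h)ℓ = 0 for all y, h ∈ A.

For fixed h, let N_h = {g : ℓ(gxᵏh) = 0 for all k ≥ 0}. Right multiplication by x on A/N_h satisfies the hypothesis of (K1). So there is a nonzero polynomial q_h with ℓ(A q_h(x) h) = 0. Now apply (K1) to left multiplication by x on A/N, where N = {h : ℓ(Ah) = 0}. This gives q. ∎

*Proof of Theorem B.* The implications 3 ⇒ 1 ⇒ 2 are clear. A linear space of singular d×d matrices has codimension at least d [D], which gives d ≤ n.

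Suppose that M satisfies condition 2 but not condition 3, with n minimal among all algebras. We may take M closed. By minimality,

$$\text{every subspace strictly containing }M\text{ meets }G(A). \tag{9}$$

Ideals below are two-sided. Products of exponentials lift from quotients, so we may divide by the largest ideal contained in M, which is closed. Thus we may assume that M contains no nonzero ideal.

The algebra A is semisimple. Otherwise (9) gives g = m+r ∈ G(A) with m ∈ M and r in the radical, and then m = g−r ∈ G(A).

The algebra A is also infinite-dimensional. Otherwise it is a product of matrix algebras, and G(A) is its whole invertible group. The product of the determinants then vanishes on M. So one of the determinants vanishes on M, which is condition 3.

By (K2), some x ∈ A has infinite spectrum. In Lemma 5 we then have q(x) ≠ 0, and the closed ideal generated by q(x) is annihilated by ℓ. Let L: A → A/M be the quotient map, and choose a nonzero closed ideal J with dim L(J) minimal. We have just shown that dim L(J) < n. In particular J ≠ A.

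By (9), choose g ∈ G(A) ∩ (M+J). Put

$$B=\mathbb C1+J,\qquad M'=\{b\in B:\ gb\in M\}.$$

Since L(gB) = L(J), the subspace M′ has codimension less than n in B. It misses G(B). By minimality there is a continuous homomorphism π of B onto some M_d(ℂ) such that π(M′) consists of singular matrices.

Let J₁ ⊂ J be any nonzero closed ideal of A. Then L(gJ₁) = L(J₁) = L(J) = L(gB), so B = M′+J₁. Therefore

$$\pi(J_1)\ne0. \tag{10}$$

In particular π(J) = M_d(ℂ). Choose e ∈ J with π(e) = I. For a ∈ A and j ∈ J ∩ ker π, we have π(aj) = π(ea)π(j) = 0, and similarly π(ja) = 0. So J ∩ ker π is a closed ideal of A, and (10) shows that it is zero.

Thus J ≅ M_d(ℂ), with identity e. The element e is central in A, because ea = eae = ae. Hence A = J × A(1−e).

Since condition 3 fails, some m₁ ∈ M has em₁ invertible in J. Write g = m₀+j with m₀ ∈ M and j ∈ J. Then (1−e)m₀ = (1−e)g lies in G(A(1−e)). For all small t ≠ 0, the second component of m₀+tm₁ still lies in that open group, and its first component is invertible. Since GL_d(ℂ) is connected, m₀+tm₁ ∈ M ∩ G(A). This is a contradiction. ∎

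## 5. Proof of Theorem C

Necessity is the argument principle.

For sufficiency, map D conformally onto a domain bounded by disjoint circles. The map extends to a homeomorphism of the closures, so we may assume that D is such a domain. We identify A(D) with its boundary values and use the classical criterion [Ru]:

$$F\in C(bD)\text{ belongs to }A(D)\iff\int_{bD}Fx\,dz=0\ \text{ for all }x\in A(D). \tag{11}$$

**Case 1: f extends meromorphically, with exactly d poles.** We argue as in [RY]. Write f = g/q, where q is a polynomial of degree d with all zeros in D, and g ∈ A(D) does not vanish at those zeros. By Hermite interpolation there is a polynomial p such that h = (eᵖ−g)/q belongs to A(D). Then W(f+h) = W(eᵖ/q) = −d, so d ≤ N.

**Case 2: f does not extend meromorphically.** For every m ≥ 1 we construct h ∈ A(D) with W(f+h) = −m. Taking m = N+1 excludes this case.

*The obstructions.* Fix a ∈ D and put φ = (z−a)ᵐ. Let ℋF denote the harmonic extension of F ∈ C(bD), and write ∂ = ∂/∂z. Let 𝒩 be the finite-dimensional space of functionals on C(bD) spanned by

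$$F\mapsto\partial^j\mathcal HF(a),\qquad F\mapsto\bar\partial^j\mathcal HF(a)\quad(0\le j<m),\qquad F\mapsto\int_\gamma\partial\mathcal HF\,dz,$$

where γ runs through a homology basis of D. Every ν ∈ 𝒩 annihilates φA(D).

By reflection, the Poisson kernel is real analytic on D × bD. Hence ν(F) = ∫_{bD} Fκ_ν dz, with κ_ν real analytic on bD. By (11), g_ν = φκ_ν belongs to A(D). Its boundary values are real analytic, so it extends holomorphically across bD. It is not identically zero if ν ≠ 0.

Define functionals on A(D) by

$$\ell_\nu(x)=\nu(\varphi fx)=\int_{bD}g_\nu fx\,dz .$$

*If ν ≠ 0, then ℓ_ν is neither zero nor a character.* Otherwise ℓ_ν annihilates (z−λ)A(D) for some λ ∈ ℂ. By (11), ψf ∈ A(D), where ψ = (z−λ)g_ν. The function ψ is holomorphic near the closure of D and is not identically zero.

The boundary zeros of ψ can be removed, as in [G4, Lemma 2.2]. Indeed, suppose F ∈ C(bD), ζ ∈ bD and (z−ζ)F ∈ A(D). Let ζ_j → ζ along the exterior normal. The functions (z−ζ)F/(z−ζ_j) belong to A(D) and converge boundedly to F on bD∖{ζ}. So F ∈ A(D) by (11).

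Removing the finitely many boundary zeros in this way, we find that qf ∈ A(D) for a nonzero polynomial q with all zeros in D. This contradicts the assumption of Case 2.

*Removing the obstructions.* Since ν ↦ ℓ_ν is injective, there is x₀ ∈ A(D) with ℓ_ν(x₀) = ν(1) for all ν ∈ 𝒩. No ℓ_ν is a character, so Corollary 2 gives u ∈ exp A(D) with

$$\nu(\varphi fu)=\nu(1)\qquad(\nu\in\mathcal N).$$

Approximate φfu by a smooth function and make a small finite-dimensional correction. This gives a smooth function F on bD with

$$\|F-\varphi fu\|_\infty<1,\qquad \nu(F)=\nu(1)\quad(\nu\in\mathcal N).$$

*Globevnik's construction.* The function ℋF is smooth up to the boundary. The holomorphic function ∂ℋF has no periods, so it has a primitive H₁ ∈ A(D) with H₁(a) = 0. Since ℋF(a) = 1, we can write

$$\mathcal HF=1+H_1+\overline{H_2},\qquad H_2\in A(D),\quad H_2(a)=0.$$

The conditions on the derivatives at a show that H₁ and H₂ vanish there to order at least m. Hence

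$$h=-\frac{H_1+H_2}{\varphi u}\in A(D).$$

On bD we have

$$\varphi u\,(f+h)=(\varphi fu-F)+1+\big(\overline{H_2}-H_2\big).$$

The first term on the right has modulus less than 1, and the last is purely imaginary. So φu(f+h) has positive real part on bD. It is therefore zero-free there, with winding number 0. Since W(φ) = m and W(u) = 0, we obtain W(f+h) = −m. ∎
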